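\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\trho}{\widetilde{\rho}}
\newcommand{\Trel}{T_{\mathrm{relax}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Critical Slowing Down of the Glauber Dynamics\\ for the Potts Model on Regular Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

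\begin{document}
\maketitle

\begin{abstract}
We study the continuous-time Glauber dynamics for the $q$-state Potts model with free boundary on the complete $b$-ary tree of height $h$, at the Kesten--Stigum point. For $q=2$, Ding, Lubetzky and Peres proved that the relaxation time there is polynomial in $h$, as the physics literature predicts for a critical point. We decide whether this persists for more than two spins.

For the ferromagnetic model with $q=3$ we show that the relaxation time is $h^{1/a+o(1)}$, where $\Gamma(1-a)^2/\Gamma(1-2a)=1/2$, so that $1/a\approx 2.53$. This is the exponent equation of the mode-coupling theory of glasses. For $q=4$ the polynomial prediction fails: the relaxation time is at least stretched exponential in $h$, although it is still subexponential. For $q\ge5$ it is exponential. For asymmetric binary channels we obtain an exponent that varies continuously with the asymmetry. To prove these results we show that the relaxation time is governed by the best trade-off between effectiveness and sensitivity among reconstruction algorithms, and we then compute this trade-off.
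\end{abstract}

\section{Introduction}
\label{sec:introduction}

A local Markov chain for a spin system is expected to relax in bounded time at high temperature, in exponential time at low temperature, and in polynomial time at the critical point (see, e.g., the discussion in \cite{DLP}). On a regular tree with free boundary the relevant size is the height, and the relevant critical point is the reconstruction threshold \cite{BKMP,MSW,RSVVY,SZ,TVVY}. In this paper we compute the degree of the polynomial for the three-state Potts model, and we show that for four states there is no such polynomial.

Let $T_h$ be the complete tree with height $h$, branching factor $b\ge2$, root $r$ and $n$ vertices. Fix a positive probability vector $\pi$ on $[q]=\{1,\dots,q\}$ and a number $\theta$ such that the channel
\[
M(x,y)=\theta\,\mathbf{1}(x=y)+(1-\theta)\pi(y)
\]
has positive entries. The \emph{broadcast measure} $\mu_h$ is the law of the configuration $\sigma$ obtained by drawing $\sigma_r$ from $\pi$ and applying $M$ independently along each edge, away from the root. We consider two families. When $\pi$ is uniform, $\mu_h$ is the Gibbs measure of the \emph{Potts model} with free boundary, which is ferromagnetic if $\theta>0$. When $q=2$ and $\pi$ is arbitrary, $M$ is a general \emph{binary channel}.

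The (heat bath) Glauber dynamics $(X_t)$ for $\mu_h$ runs as follows:
\begin{itemize}
\item every vertex has an independent Poisson clock of rate one;
\item when the clock at $v$ rings, the spin at $v$ is redrawn from $\mu_h$ conditioned on all the other spins.
\end{itemize}
We write $\Trel$ for the inverse of its spectral gap and $\Tmix$ for its total variation mixing time. The relaxation time of the discrete-time chain is $n\Trel$.

\emph{Non-reconstruction} means that the conditional law of $\sigma_r$ given the spins at depth $k$ tends to $\pi$ in probability as $k\to\infty$. It fails when $b\theta^2>1$ \cite{KS}. We work throughout at the \emph{Kesten--Stigum point}
\[
b\theta^2=1 .
\]
Non-reconstruction is known to hold at this point, which is therefore the reconstruction threshold, in the following cases. Borgs, Chayes, Mossel and Roch \cite[Theorem 1]{BCMR} proved it for every $b$ and all binary channels with $\pi$ close enough to uniform. For the Potts model with $q=3$ and either sign of $\theta$, it was proved by Sly \cite{Sly} for large $b$, and in the recent preprint \cite{O3} for every $b$. For $q=4$, $\theta>0$ and every $b$, it is proved in the preprint \cite{O4}.

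The dynamics at this point has been studied for the Ising model, that is, for $q=2$ and $\pi$ uniform. Berger, Kenyon, Mossel and Peres \cite{BKMP} proved $\Trel=\Omega(h)$ and asked for the true order. Ding, Lubetzky and Peres \cite{DLP} proved $\Omega(h^2)\le\Trel\le h^{O(1)}$. Their test function gives $\Omega(h^2)$ for every channel above, but their upper bound uses correlation inequalities for the Ising model. For the Potts model with $q\ge3$ we know of no earlier upper bound other than the general bound $e^{O(h)}$ of \cite{BKMP}.

The answer turns out to depend on one parameter, namely
\begin{equation}
\label{eq:lambda}
\lambda=\frac{q-2}{2}\ \text{ for the Potts model},\qquad
\lambda=\frac{(\pi(1)-\pi(2))^2}{2\pi(1)\pi(2)}\ \text{ for a binary channel}.
\end{equation}
We assume $\lambda>0$, which excludes only the Ising model. The function
\[
g(\alpha)=\frac{\Gamma(1-\alpha)^2}{\Gamma(1-2\alpha)}
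\]
decreases strictly from $1$ to $0$ on $[0,1/2)$, and $g(\alpha)=1-\Theta(\alpha^2)$ near $0$. When $\lambda<1$, let $a\in(0,1/2)$ be the solution of $g(a)=\lambda$. Let $\Corr_h(t)$ be the correlation coefficient of $\mathbf 1(X_0(r)=1)$ and $\mathbf 1(X_t(r)=1)$ for the stationary dynamics. Our results are as follows.

\begin{theorem}
\label{thm:main}
For the Potts model or a binary channel with $b\theta^2=1$, the Glauber dynamics on $T_h$ satisfies the following as $h\to\infty$.
\begin{enumerate}
\item {\bf For $0<\lambda<1$:}
\begin{enumerate}
\item\label{it:poly-lower} $\Trel\ge h^{1/a-o(1)}$.
\item\label{it:poly-upper} If non-reconstruction holds, then
\[
\Trel=h^{1/a+o(1)}\qquad\text{and}\qquad \Tmix\le h^{2+1/a+o(1)} .
\]
\item\label{it:decay} If non-reconstruction holds, then for each $\eps>0$, uniformly in $1\le t\le h^{1/a-\eps}$,
\[
\Omega(t^{-a-\eps})\le\Corr_h(t)\le O(t^{-a+\eps}).
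\]
\end{enumerate}
\item {\bf For $\lambda=1$:}
\begin{enumerate}
\item\label{it:marg-lower} $\Trel\ge\exp(\Omega(h^{1/13}))$.
\item\label{it:marg-upper} If non-reconstruction holds, then $\Trel\le\exp(o(h))$.
\end{enumerate}
\item\label{it:exp} {\bf For $\lambda>1$:} $\Trel=\exp(\Theta(h))$.
\end{enumerate}
\end{theorem}

With the non-reconstruction results quoted above, this covers every ferromagnetic Potts model with at least three states.

\begin{corollary}
For the Potts model with $b\ge2$ and $\theta=1/\sqrt b$:
\begin{itemize}
\item if $q=3$, then $\Trel=h^{1/a+o(1)}$ with $g(a)=1/2$, so $1/a\approx2.53$, and $\Tmix$ is polynomial in $h$;
\item if $q=4$, then $\exp(\Omega(h^{1/13}))\le\Trel\le\exp(o(h))$;
\item if $q\ge5$, then $\Trel=n^{\Theta(1)}$.
\end{itemize}
\end{corollary}

\begin{remark*}
The exponent $1/a$ does not depend on $b$ or on the sign of $\theta$. It does depend on the channel: by \cite{BCMR} and Part \ref{it:poly-upper}, for each $b$ every exponent in some interval $(2,2+\eps_b)$ is attained by a critical binary channel. For $\lambda=1$ our two bounds do not match, and we do not expect $1/13$ to be optimal.
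\end{remark*}

The equation $g(a)=\lambda$ comes from the mode-coupling theory of the glass transition; see G\"otze \cite{Gotze}. Non-rigorous arguments compute $\lambda$ from static quantities in mean-field spin glasses \cite{CFLPRR}, including the Potts glass \cite{CPR}, and derive the same equation for kinetically constrained models on trees \cite{PR}. For one such constrained model, Cancrini, Martinelli, Roberto and Toninelli \cite{CMRT} proved polynomial bounds at criticality with non-matching exponents. Theorem \ref{thm:main} derives the equation for the Glauber dynamics of a nearest-neighbor model with bounded degree and no disorder.

Our starting point is the idea of Restrepo, \v{S}tefankovi\v{c}, Vera, Vigoda and Yang \cite{RSVVY} that an effective reconstruction algorithm of low sensitivity forces slow relaxation. They applied it to the hard-core model inside the reconstruction region. At the threshold the effectiveness of any algorithm reading the leaves tends to zero, so we must optimize its ratio to the sensitivity. We show that the optimal ratio bounds the relaxation time from both sides, and we derive matching upper and lower recursions for it. These are dynamical counterparts of Sly's second-order expansion of the reconstruction recursion \cite{Sly}, in which $q=4$ is also the borderline case. Estimating a resolvent through the low-degree terms of an orthogonal expansion is familiar from work on superdiffusion \cite{LQSY}.

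Section \ref{sec:background} fixes notation, and Section \ref{sec:approach} relates reconstruction algorithms to the relaxation time. The lower bounds (Parts \ref{it:poly-lower}, \ref{it:marg-lower} and \ref{it:exp}) are proved in Section \ref{sec:lower}. The remaining parts are proved in Section \ref{sec:upper}.

\section{Background}
\label{sec:background}

The letters $c,C$ and the notation $O(\cdot)$ stand for positive constants depending only on $b,\theta,\pi$, unless a subscript or the text indicates a further dependence. No constant depends on $h$ or on the variable $s$ below. We write $T_v$ for the subtree rooted at $v$ and $L_k$ for the set of vertices at depth $k$, and we put
\[
A=1-1/b,\qquad d=q-1 .
\]
For $v\in L_\ell$ and $1\le j\le\ell$, exactly $Ab^j$ vertices of $L_\ell$ are at distance $2j$ from $v$. Hence
\begin{equation}
\label{eq:count}
\sum_{w\in L_\ell\setminus\{v\}}\theta^{\dist(v,w)}=A\ell .
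\end{equation}

\paragraph{Spins as vectors.}
Choose $\phi:[q]\to\mathbb R^d$ whose coordinates, together with the constant $1$, form an orthonormal basis of $L^2(\pi)$. Then $\pi(y)(1+\phi(x)\cdot\phi(y))=\mathbf 1(x=y)$ and $M\phi=\theta\phi$. Let $\kappa=\E_\pi[\phi\otimes\phi\otimes\phi]$. Since $|\kappa|^2=\sum_{x,y}\pi(x)\pi(y)(\phi(x)\cdot\phi(y))^3$, both cases of \eqref{eq:lambda} read
\[
|\kappa|^2=2d\lambda .
\]
Write $\phi_v=\phi(\sigma_v)$ and $\phi_S=\bigotimes_{v\in S}\phi_v$. By reversibility and the Markov property,
\begin{equation}
\label{eq:moments}
\E[\phi_v\otimes\phi_w]=\theta^{\dist(v,w)}I,\qquad
\E[\phi_u\otimes\phi_v\otimes\phi_w]=\theta^{k}\kappa,
\end{equation}
where $k$ is half the sum of the three distances between $u,v,w$. In $T_{h+\ell}$, the configurations on the subtrees $T_v$, $v\in S\subseteq L_\ell$, have joint density
\begin{equation}
\label{eq:density}
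\sum_{S'\subseteq S}\langle\E\phi_{S'},\phi_{S'}\rangle
\end{equation}
with respect to independent copies of $\mu_h$. The same formula holds if $\sigma_r$ is adjoined, with reference law $\pi$.

In the Potts model, permutations of the spins act on $\phi$ through an irreducible orthogonal representation. So every symmetric $d\times d$ matrix invariant under this action is a multiple of $I$. For $d=1$ this is trivial. We refer to this fact as \emph{symmetry}.

\paragraph{The Dirichlet form.}
Let $\sigma^{v,x}$ be $\sigma$ with the spin at $v$ set to $x$. For a vertex set $U$ and $s\ge0$, define
\begin{gather*}
\G_U(f,f')(\sigma)=\sum_{v\in U}\Cov_{x\sim\pi}\big(f(\sigma^{v,x}),f'(\sigma^{v,x})\big),\\
\Dir(f,f')=\E\,\G_{T_h}(f,f'),\qquad \Dir_s(f,f')=\Dir(f,f')+s\,\E[ff'] .
\end{gather*}
We drop the second argument when $f'=f$, and for vector-valued functions we sum over coordinates. The conditional probabilities of a single spin are bounded below, so $\Dir$ is within constant factors of the Dirichlet form of the Glauber dynamics. Therefore
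\[
\Trel=\Theta(\tau_h),\qquad\text{where}\quad\tau_h=\sup_f\frac{\Var f}{\Dir(f)}\ge1 .
\]
The advantage of $\G_U$ is that it does not change when a tree is attached to a larger one. For example, $\mu_{h+1}$ is within a constant factor of $\pi\otimes\mu_h^{\otimes b}$, so tensorization gives $\tau_{h+1}\le C\tau_h$. This is the upper bound in Part \ref{it:exp}.

\begin{lemma}
\label{lem:local}
If $|U|\le k$ and $\E[Y\mid\sigma_{T_h\setminus U}]=0$, then $2\E[Yf]-\E\,\G_U(f)\le C_k\,\E Y^2$ for every $f$.
\end{lemma}
\begin{proof}
Given the other spins, the law of $\sigma_U$ is within a factor $C_k$ of $\pi^{\otimes U}$. The Efron--Stein inequality thus gives $\E\Var(f\mid\sigma_{T_h\setminus U})\le C_k\E\,\G_U(f)$. Now apply Cauchy--Schwarz.
\end{proof}

\paragraph{Spectral measures.}
For a measure $\nu$ on $(0,\infty)$ put $\rho_\nu(t)=\int e^{-xt}\nu(dx)$ and
\[
R_\nu(s)=\int_0^\infty e^{-st}\rho_\nu(t)\,dt=\int\frac{\nu(dx)}{s+x},\qquad
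Q_\nu(s)=\int_0^\infty e^{-st}\rho_\nu(t)^2\,dt .
\]
Since $\rho_\nu$ is decreasing,
\begin{equation}
\label{eq:tauber}
\rho_\nu(t)\le e\,R_\nu(1/t)/t .
\end{equation}
By Tonelli's theorem,
\begin{equation}
\label{eq:swap}
\int_0^\infty e^{-st}\rho_\nu\rho_{\nu'}\,dt=\int R_\nu(s+x)\,\nu'(dx)=\int R_{\nu'}(s+x)\,\nu(dx).
\end{equation}
Using \eqref{eq:swap} to replace one factor at a time, we see that $R_\nu\le R_{\nu'}$ on $(0,\infty)$ implies $Q_\nu\le Q_{\nu'}$.

\section{Approach: Effectiveness versus Sensitivity}
\label{sec:approach}

We call any real function $f$ of the configuration a \emph{reconstruction algorithm}. Its \emph{effectiveness} is $\E[\phi_r^{(1)}f]$, where $\phi^{(1)}$ is the first coordinate of $\phi$, and its \emph{sensitivity} is $\Dir(f)$. For a Boolean function of the leaves, $\Dir(f)$ is comparable to the expected number of leaves at which a change alters the output. Up to normalization, this is the average sensitivity of \cite{RSVVY}. We allow $f$ to read every level, since reading the top of the tree is penalized by the sensitivity.

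For $s\ge0$ let
\[
R_h(s)=\sup_f\frac{\E[\phi_r^{(1)}f]^2}{\Dir_s(f)} .
\]
Thus $R_h(0)$ is the best ratio of squared effectiveness to sensitivity. The parameter $s$ is needed to obtain a closed recursion.

Let $H$ be the self-adjoint operator on $L^2(\mu_h)$ with quadratic form $\Dir$. By symmetry, the matrix-valued spectral measure of $\phi_r$ with respect to $H$ is $\nu_hI$, for a probability measure $\nu_h$ on $[1/\tau_h,\infty)$. Hence
\begin{equation}
\label{eq:variational}
R_h(s)=R_{\nu_h}(s)=\frac1d\sup_F\big\{2\E[\phi_r\cdot F]-\Dir_s(F)\big\},
\end{equation}
where $F$ takes values in $\mathbb R^d$. The supremum is attained at $u=(s+H)^{-1}\phi_r$, which has mean zero. The mean of $\nu_h$ is $\Dir(\phi_r^{(1)})=1$. From this and the support of $\nu_h$ we get
\begin{equation}
\label{eq:easy}
R_h(s)\ge\frac1{1+s},\qquad R_h(0)\le\tau_h,\qquad R_h(0)\le2R_h(1/\tau_h).
\end{equation}

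The simplest algorithm on $T_{h+\ell}$ runs $u$ on each subtree $T_v$, $v\in L_\ell$, and adds up the outputs $u_v$:
\[
F_1=\theta^\ell\sum_{v\in L_\ell}u_v .
\]
We have $\E[\phi_v\otimes u_v]=R_h(s)I$. So \eqref{eq:moments} and \eqref{eq:density} give $\E[\phi_r\cdot u_v]=\theta^\ell dR_h(s)$, and $\E[u_v\cdot u_w]=\theta^{\dist(v,w)}dR_h(s)^2$ for $v\ne w$. Using $b\theta^2=1$ and \eqref{eq:count}, we obtain
\begin{equation}
\label{eq:linear}
\E[\phi_r\cdot F_1]=dR_h(s),\quad \Dir(F_1)=\Dir(u),\quad \E|F_1|^2=\E|u|^2+dA\ell R_h(s)^2 .
\end{equation}
Since $\Dir_s(u)=dR_h(s)$, the best multiple of $F_1$ shows that
\begin{equation}
\label{eq:crude}
R_{h+\ell}(s)\ge\frac{R_h(s)}{1+A\ell sR_h(s)} .
\end{equation}
In particular $R_h(0)$ is nondecreasing in $h$.

The next theorem reduces our problem to the growth of $R_h(0)$. Its first inequality is a critical version of the sensitivity bound of \cite{RSVVY}. The second is a converse, and its proof uses the decomposition by levels of Martinelli, Sinclair and Weitz \cite{MSW}. The third follows their comparison of the log-Sobolev constant with the spectral gap.

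\begin{theorem}
\label{thm:sensitivity}
For all $h,\ell\ge1$,
\[
\tau_{h+\ell}\ge A\ell R_h(0),\qquad \tau_h\le ChR_h(0),\qquad \Tmix\le Ch^2\max_{k\le h}\tau_k .
\]
\end{theorem}

\begin{proof}
For the first inequality, use $F_1$ with $s=0$ as a test function and apply \eqref{eq:linear}.

For the second, let $\F_k$ be generated by the spins at depth at most $k$, and let $\F_{-1}$ be trivial. Given $\F_{k-1}$, the spins of $L_k$ are independent. Write $\Var_v$ for the variance in $\sigma_v$ under its conditional law given $\sigma_{T_h\setminus T_v}$. By the Efron--Stein and Jensen inequalities,
\begin{equation}
\label{eq:levels}
\Var f=\sum_{k=0}^h\E\Var\big(\E[f\mid\F_k]\mid\F_{k-1}\big)
\le\sum_{k=0}^h\sum_{v\in L_k}\E\Var_v\big(\E[f\mid\sigma_{T_h\setminus T_v},\sigma_v]\big).
\end{equation}
Fix $v\in L_k$ and the spins outside $T_v$, and regard $f$ as a function on $T_v$. The conditional law on $T_v$ differs from $\mu_{h-k}$ by a factor that depends only on $\sigma_v$ and lies in $[c,C]$. So the variance in \eqref{eq:levels} is at most
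\[
C\,\big|\E_{\mu_{h-k}}[\phi_vf]\big|^2\le C\,R_{h-k}(0)\,\E[\G_{T_v}(f)\mid\sigma_{T_h\setminus T_v}] .
\]
Subtrees rooted at one level are disjoint. Hence $\Var f\le C\sum_kR_{h-k}(0)\Dir(f)\le ChR_h(0)\Dir(f)$.

For the third, note that \eqref{eq:levels} also holds with entropy in place of variance and $f^2$ in place of $f$, because entropy tensorizes and is convex. Again fix the spins outside $T_v$, and let $\psi(y)=\E[f^2\mid\sigma_v=y]^{1/2}$. The log-Sobolev inequality on $[q]$ gives $\Ent_v(\psi^2)\le C\Var_v\psi$. The triangle inequality gives $(\psi(y)-|\E f|)^2\le\E[(f-\E f)^2\mid\sigma_v=y]$. So $\Var_v\psi$ is at most the conditional variance of $f$ on $T_v$, which is at most $C\tau_{h-k}\E[\G_{T_v}(f)\mid\sigma_{T_h\setminus T_v}]$. Summing, $\Ent(f^2)\le Ch\max_k\tau_k\,\Dir(f)$. By \cite[Theorem 3.7]{DS}, the mixing time exceeds the constant in this inequality by a factor of at most $O(1+\log\log(1/\min\mu_h))=O(h)$.
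\end{proof}

We now outline the rest of the proof. Sections \ref{sec:lower} and \ref{sec:upper} establish lower and upper versions of the approximate recursion
\[
R_{h+\ell}(s)-R_h(s)\approx A\ell\,\big[\lambda Q_{\nu_h}(s)-sR_h(s)^2\big].
\]
The negative term is already visible in \eqref{eq:crude}. The positive term is the gain from also using products of the outputs of two subtrees. If $\rho_\nu(t)=t^{-\alpha}$, then $sR_\nu^2=g(\alpha)Q_\nu$. So power laws with $\alpha>a$ serve as lower barriers, and those with $\alpha<a$ serve as upper barriers. Joining the subtrees to the top of the tree creates errors comparable to the increment over a few levels. We therefore advance a large number $\ell$ of levels at a time.

\section{A Quadratic Algorithm: Proof of the Lower Bounds}
\label{sec:lower}

Nothing in this section assumes non-reconstruction. Fix $\ell\ge2$ and put $\eta=\ell^{-2}$. Let $\nu_h'\le\nu_h$ be the part of $\nu_h$ of total mass $\eta$ that lies closest to $0$, splitting an atom if necessary. The quadratic part of our algorithm uses only these slowest modes, which keeps its higher-order terms small.

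\begin{lemma}
\label{lem:lower-step}
If $s>0$ and $sR_h(s)\le\eta$, then
\[
R_{h+\ell}(s)\ge R_h(s)-A\ell sR_h(s)^2+(A\lambda\ell-C)\,Q_{\nu_h'}(s),
\]
where $C$ does not depend on $\ell$.
\end{lemma}

We iterate this inequality against a power law whose cutoff moves to longer and longer times.

\begin{lemma}
\label{lem:lower-barrier}
There is a constant $C_1$, depending only on $b,\theta,\pi$, with the following property. Let $0\le\alpha<1/2$ and $\ell\ge\max\{2,1/(1-2\alpha)\}$ satisfy $\ell(\lambda-g(\alpha))\ge C_1$. Put
\[
m=\ell^{-5},\qquad\omega_0=1,\qquad\omega_{k+1}=\omega_k(1-m\omega_k^\alpha/8).
\]
Then for all $h\ge0$ and $s\ge0$, with $k=\lfloor h/\ell\rfloor$,
\[
R_h(s)\ge R_k^*(s):=m\int_0^\infty e^{-(s+\omega_k)t}(1+t)^{-\alpha}\,dt .
\]
\end{lemma}

Both lemmas are proved in Section \ref{sec:lower-proofs}. We first deduce the lower bounds. Restricting the integral to $t\le1/(s+\omega_k)$ gives
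\begin{equation}
\label{eq:Rlower}
R_h(s)\ge c\,m\,(s+\omega_k)^{\alpha-1}\qquad(0\le s\le1).
\end{equation}
The inequality $(1-x)^{-\alpha}\ge1+\alpha x$ gives $\omega_k^{-\alpha}\ge1+\alpha mk/8$.

\begin{proof}[Proof of Parts \ref{it:poly-lower}, \ref{it:marg-lower} and \ref{it:exp} of Theorem \ref{thm:main}]
If $\lambda<1$, fix $\alpha\in(a,1/2)$ and a large enough $\ell$. Then $\omega_k\le C_\alpha h^{-1/\alpha}$, so $R_h(0)\ge c_\alpha h^{1/\alpha-1}$. The first inequality of Theorem \ref{thm:sensitivity}, applied with the height split in half, gives $\tau_h\ge c_\alpha h^{1/\alpha}$. Let $\alpha$ decrease to $a$.

If $\lambda=1$, then for small $\alpha$ we may take $\ell=\lceil C\alpha^{-2}\rceil$. For $h\ge\ell$ this gives $\alpha mk/8\ge c\,\alpha^{13}h$. Choose $\alpha=Ch^{-1/13}$ with $C$ so large that $\omega_k^{-\alpha}\ge e$. For large $h$ we get $\tau_h\ge R_h(0)\ge c\,\ell^{-5}e^{1/\alpha-1}\ge\exp(c\,h^{1/13})$.

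If $\lambda>1$, take $\alpha=0$ and a large fixed $\ell$. Then $\omega_k=(1-m/8)^k$, so $\tau_h\ge R_h(0)\ge c\,e^{ch}$. The matching upper bound was noted in Section \ref{sec:background}.
\end{proof}

\subsection{Proofs.}
\label{sec:lower-proofs}

\begin{proof}[Proof of Lemma \ref{lem:lower-step}]
Write $R=R_h(s)$, $Q=Q_{\nu_h'}(s)$ and $\chi=d\nu_h'/d\nu_h$, so that $0\le\chi\le1$ and $sQ\le\eta^2$. Let $\psi_t=\chi(H)e^{-tH}\phi_r$, a mean-zero vector-valued function on $T_h$. For two configurations $\sigma,\sigma'$ on $T_h$ define
\[
W(\sigma,\sigma')=\int_0^\infty e^{-st}\,\kappa[\psi_t(\sigma),\psi_t(\sigma')]\,dt\in\mathbb R^d,
\]
where $\kappa[\cdot,\cdot]$ denotes contraction of two indices. The function $W$ is symmetric and has mean zero in each argument. Under $\mu_h\otimes\mu_h$, with $\phi_r'=\phi(\sigma_r')$, the spectral theorem gives
\begin{equation}
\label{eq:W}
\E[W\otimes\phi_r\otimes\phi_r']=Q\kappa,\qquad
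\Dir_s(W)=|\kappa|^2\iint\frac{\chi(x)^2\chi(y)^2}{s+x+y}\,\nu_h(dx)\nu_h(dy)\le|\kappa|^2Q .
\end{equation}
Integrating $W\otimes\phi_r'$ over $\sigma'$ alone gives the contraction of $\kappa$ with $Y=\chi(H)R_{\nu_h'}(s+H)\phi_r$. Since $xR_{\nu_h'}(x)\le\eta$ for all $x$, \eqref{eq:swap} yields
\begin{equation}
\label{eq:Y}
\Dir_s(Y)=d\int\chi(x)^2(s+x)R_{\nu_h'}(s+x)^2\,\nu_h(dx)\le d\eta Q .
\end{equation}

\emph{The algorithm.} For distinct $v,w\in L_\ell$ in $T_{h+\ell}$, let $W_{vw}=W(\sigma_{T_v},\sigma_{T_w})$. If $\dist(v,w)=2j$, put
\[
\gamma_{vw}=\gamma_j\theta^{\ell+j},\qquad\text{where }\gamma_j=1\text{ for }j\ge2\text{ and }\gamma_1=-\sum_{j=2}^\ell\theta^{j-1}.
\]
Then $\gamma_1=O(1)$, and this choice makes
\begin{equation}
\label{eq:balance}
\sum_{w\ne v}\gamma_{vw}\theta^{\dist(v,w)}=A\theta^\ell\sum_{j=1}^\ell\gamma_j\theta^j=0\qquad\text{for every }v\in L_\ell .
\end{equation}
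We use $F_1+F_2$ in \eqref{eq:variational}, where $F_2=\sum_{\{v,w\}}\gamma_{vw}W_{vw}$. By \eqref{eq:linear}, $F_1$ alone contributes $d(R-A\ell sR^2)$. It remains to estimate $\E[\phi_r\cdot F_2]$, $\Dir_s(F_1,F_2)$ and $\Dir_s(F_2)$.

All expectations are computed from \eqref{eq:moments} and \eqref{eq:density}, and all sums run over distinct vertices of $L_\ell$. Put $K_{vw}=|\theta|^{\dist(v,w)/2}$. Then
\[
|\gamma_{vw}|\le Cb^{-\ell/2}K_{vw},\qquad \sum_wK_{vw}^2\le\ell,\qquad K_{vw}K_{vw'}\le K_{ww'} .
\]
Applying $2xy\le x^2+y^2$ to the two unsquared factors, we get
\begin{equation}
\label{eq:sums}
b^{-\ell}\sum_{v,w,w'}K_{vw}K_{vw'}K_{ww'}^2\le\ell^2,\qquad
b^{-\ell}\sum_{v,w,v',w'}K_{vw}^2K_{v'w'}^2K_{vv'}K_{ww'}\le\ell^3 .
\end{equation}

\emph{Effectiveness.} There are $\frac12Ab^{\ell+j}$ pairs at distance $2j$. For each of them, \eqref{eq:W} gives $\E[\phi_r\cdot W_{vw}]=\theta^{\ell+j}|\kappa|^2Q$. Hence
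\begin{equation}
\label{eq:eff}
\E[\phi_r\cdot F_2]=\tfrac12A|\kappa|^2Q\sum_{j=1}^\ell\gamma_j=(dA\lambda\ell+O(1))\,Q .
\end{equation}

\emph{The cross term.} The subtrees $T_v,T_w$ have joint density $1+\theta^{\dist(v,w)}\phi_v\cdot\phi_w$. The term $1$ contributes nothing to $\Dir_s(u_v,W_{vw})$, because $W$ has mean zero in its second argument. So $\Dir_s(u_v,W_{vw})$ equals $\theta^{\dist(v,w)}$ times a number that does not depend on $v,w$. By \eqref{eq:balance} these terms cancel exactly.

For $v\notin\{w,w'\}$ we have $\Dir(u_v,W_{ww'})=0$. Only the top-order term of \eqref{eq:density} contributes to $\E[u_v\cdot W_{ww'}]$, whose absolute value is therefore $K_{vw}K_{vw'}K_{ww'}|\kappa|^2RQ$. By \eqref{eq:sums},
\begin{equation}
\label{eq:cross}
|\Dir_s(F_1,F_2)|\le C\ell^2sRQ\le CQ .
\end{equation}

\emph{Sensitivity.} The mean $\E W_{vw}$ is $\theta^{\dist(v,w)}$ times a fixed vector of length $O(Q)$. So $\E F_2=0$ by \eqref{eq:balance}, and $\Dir_s(F_2)=\Dir(F_2)+s\Var F_2$. We expand this bilinearly. There are three kinds of terms.

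Terms with two equal pairs contribute at most
\[
\sum_{j=1}^\ell\tfrac12A\gamma_j^2(1+Cb^{-j})|\kappa|^2Q\le(dA\lambda\ell+C)Q,
\]
by \eqref{eq:W} and the bound $1+Cb^{-j}$ on the joint density of two subtrees at distance $2j$.

Next take pairs $\{v,w\}$ and $\{v,w'\}$. Only the terms of \eqref{eq:density} that contain both $\phi_w$ and $\phi_{w'}$ contribute to $\Dir_s(W_{vw},W_{vw'})$. Their coefficients are functions of $\sigma_v$ of size $O(K_{ww'}^2)$. We integrate over $T_w$ and $T_{w'}$, apply Cauchy--Schwarz pointwise on $T_v$, and use \eqref{eq:Y}. This gives the bound $CK_{ww'}^2\eta Q$. The product $s|\E W_{vw}||\E W_{vw'}|$ obeys the same bound. By \eqref{eq:sums}, these terms total at most $C\ell^2\eta Q$.

Finally take disjoint pairs $\{v,w\}$ and $\{v',w'\}$. Then $\Dir(W_{vw},W_{v'w'})=0$, and the covariance of $W_{vw}$ and $W_{v'w'}$ is at most $CQ^2\,|\Cov(\phi_v\otimes\phi_w,\phi_{v'}\otimes\phi_{w'})|$ in absolute value. Suppose that the paths $vw$ and $v'w'$ share no edge, and let $z,z'$ be their nearest points. Conditioning on $\sigma_z,\sigma_{z'}$ shows that the last covariance is at most
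\[
C|\theta|^{\dist(v,w)+\dist(v',w')+\dist(z,z')}=CK_{vw}K_{v'w'}K_{vv'}K_{ww'} .
\]
Otherwise, after possibly exchanging $v'$ and $w'$, the paths $vv'$ and $ww'$ share no edge and have smaller total length. Then both the fourth moment and the product of the second moments are $O(K_{vv'}^2K_{ww'}^2)$. In either case, multiplying by $|\gamma_{vw}\gamma_{v'w'}|$ gives the second sum in \eqref{eq:sums}, up to relabeling. So these terms total at most $C\ell^3sQ^2\le C\ell^3\eta^2Q$.

Since $\eta=\ell^{-2}$, we have shown that $\Dir_s(F_2)\le(dA\lambda\ell+C)Q$. Together with \eqref{eq:eff} and \eqref{eq:cross}, this gives
\[
2\E[\phi_r\cdot F_2]-2\Dir_s(F_1,F_2)-\Dir_s(F_2)\ge(dA\lambda\ell-C)Q .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower-barrier}]
By continuity we may assume $s>0$. We have $R_k^*(s)\le m/(s+\omega_k)$, so \eqref{eq:easy} proves the claim when $k=0$ and when $s>1$. Assume that $R_h\ge R_k^*$ on $(0,\infty)$, fix $s\le1$, and write $\omega=\omega_k$. We must show that $R_{h+\ell}(s)\ge R_{k+1}^*(s)$.

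If $sR_h(s)>\eta$, then \eqref{eq:crude} gives $R_{h+\ell}(s)\ge\eta/(2s)\ge m/s$, which suffices. So assume $sR_h(s)\le\eta$, and put $Q=Q_{\nu_h'}(s)$.

We first bound $Q$ from below. Let $x_\eta$ be the largest point in the support of $\nu_h'$. Since $\nu_h$ has mean $1$ and $\eta\le1/2$, we have $x_\eta\le2$. Therefore
\begin{equation}
\label{eq:Qsmall}
Q\ge\frac{\eta^2}{s+2x_\eta}\ge\max\Big\{\frac{\eta^2}{2(s+x_\eta)},\ \frac{\eta^2}5\Big\}.
\end{equation}
The function $m(1+t)^{-\alpha}e^{-\omega t}$ equals $\rho_{\nu^*}(t)$ for a measure $\nu^*$ of mass $m$: a shifted gamma measure, or an atom if $\alpha=0$. For $x\ge0$ the induction hypothesis gives
\[
R_{\nu_h'}(s+x)\ge R_h(s+x)-\frac1{s+x_\eta}\ge R_{\nu^*}(s+x)-\frac1{s+x_\eta}.
\]
Now use $\rho_{\nu_h'}^2\ge2\rho_{\nu_h'}\rho_{\nu^*}-\rho_{\nu^*}^2$, then \eqref{eq:swap}, and then \eqref{eq:Qsmall}:
\[
Q\ge Q_{\nu^*}(s)-\frac{2m}{s+x_\eta}\ge Q_{\nu^*}(s)-\frac4\ell\,Q .
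\]
Let $Q^\circ=m^2\Gamma(1-2\alpha)(s+2\omega)^{2\alpha-1}$. Shifting the variable of integration shows that $Q^\circ\le Q_{\nu^*}(s)+m^2/(1-2\alpha)$. By \eqref{eq:Qsmall}, $m^2/(1-2\alpha)\le\ell^{-9}\le Q/\ell$. Hence $Q^\circ\le(1+5/\ell)Q$.

For the negative term, the inequality $(s+\omega)^2\ge s(s+2\omega)$ gives
\[
sR_k^*(s)^2\le m^2\Gamma(1-\alpha)^2\,s\,(s+\omega)^{2\alpha-2}\le g(\alpha)Q^\circ .
\]
The map $x\mapsto x-A\ell sx^2$ is increasing on $[0,\eta/s]$. So if $C_1$ is large, Lemma \ref{lem:lower-step} yields
\[
R_{h+\ell}(s)-R_k^*(s)\ge\Big(\frac{A\lambda\ell-C}{1+5/\ell}-A\ell g(\alpha)\Big)Q^\circ\ge Q^\circ\ge\frac{m^2}2(s+\omega)^{2\alpha-1}.
\]
On the other hand, $\int_0^\infty te^{-yt}(1+t)^{-\alpha}dt\le y^{\alpha-2}$ and $\omega_{k+1}\ge\omega/2$. Therefore
\[
R_{k+1}^*(s)-R_k^*(s)\le m\cdot\frac{m\omega^{1+\alpha}}8\cdot4(s+\omega)^{\alpha-2}\le\frac{m^2}2(s+\omega)^{2\alpha-1},
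\]
which completes the induction.
\end{proof}

\section{Upper Bounds via Freezing the Root}
\label{sec:upper}

In this section non-reconstruction is assumed. We must show that no algorithm is much better than the one in Section \ref{sec:lower}. We pass to the dynamics in which the root is never updated, because subtrees with frozen roots evolve independently.

For $h\ge1$, let $\mu^x$ be the law of the spins on $T_h\setminus\{r\}$ given $\sigma_r=x$. Put
\[
\bar\mu=\sum_x\pi(x)\mu^x,\qquad\delta=\sum_x\pi(x)\phi(x)\mu^x,\qquad\text{so that}\quad\mu^x=\bar\mu+\phi(x)\cdot\delta .
\]
The part of $\phi_r$ will be played by the $\mathbb R^d$-valued function
\[
D(\sigma)=\delta(\sigma_{T_h\setminus\{r\}})\big/\mu^{\sigma_r}(\sigma_{T_h\setminus\{r\}}).
\]
The ratios $\mu^x/\mu^y$ lie in $[c,C]$, so $|D|\le C$. The definition also gives
\begin{equation}
\label{eq:D}
\E[D\mid\sigma_r]=0,\qquad\E[\phi_r-D\mid\sigma_{T_h\setminus\{r\}}]=0 .
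\end{equation}

Let $H^x$ be the operator on $L^2(\mu^x)$ with form $\E_{\mu^x}\G_{T_h\setminus\{r\}}$, and define the positive semidefinite matrices $P^x(t)=\E_{\mu^x}[D\otimes e^{-tH^x}D]$. By symmetry, $\sum_x\pi(x)P^x(t)=\trho_h(t)I$, where $\trho_h=\rho_\nu$ for a measure $\nu$ on $(0,\infty)$ of mass at most $C$. In particular $\|P^x(t)\|\le C\trho_h(t)$. Write $\tR_h=R_\nu$ and $\tQ_h=Q_\nu$. Then
\begin{equation}
\label{eq:frozen}
\tR_h(s)=\frac1d\sup_F\big\{2\E[D\cdot F]-\E\,\G_{T_h\setminus\{r\}}(F)-s\E|F|^2\big\}.
\end{equation}
By \eqref{eq:variational}, \eqref{eq:D} and Lemma \ref{lem:local} with $U=\{r\}$,
\begin{equation}
\label{eq:compare}
R_h(s)\le\tR_h(s)+C .
\end{equation}

Non-reconstruction enters only through the following qualitative statement.

\begin{lemma}
\label{lem:qualitative}
We have $\sup_hs\tR_h(s)\to0$ as $s\to0$, and $\sup_h\trho_h(t)\to0$ as $t\to\infty$.
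\end{lemma}

The main step is a recursion whose leading coefficients match those of Lemma \ref{lem:lower-step}.

\begin{lemma}
\label{lem:upper-step}
For every $\eps\in(0,1)$ there are $\ell$, $s_0\in(0,1]$ and $C_\eps$ such that, for all $h\ge1$ and $0<s\le s_0$,
\[
\tR_{h+\ell}(s)\le\tR_h(s)+A\ell\big[(\lambda+\eps)\tQ_h(s)-(1-\eps)s\tR_h(s)^2\big]+C_\eps .
\]
\end{lemma}

This recursion turns the qualitative decay into a power law.

\begin{lemma}
\label{lem:upper-barrier}
If $\lambda<1$ and $0<\alpha<a$, then $\tR_h(s)\le C_\alpha s^{\alpha-1}$ for all $h\ge1$ and $s>0$.
\end{lemma}

The three lemmas are proved in Section \ref{sec:upper-proofs}. They complete the proof of the main theorem as follows.

\begin{proof}[Proof of Parts \ref{it:poly-upper}, \ref{it:decay} and \ref{it:marg-upper} of Theorem \ref{thm:main}]
Let $\lambda<1$ and $0<\alpha<a$. By Theorem \ref{thm:sensitivity}, \eqref{eq:easy}, \eqref{eq:compare} and Lemma \ref{lem:upper-barrier},
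\[
\tau_h\le ChR_h(0)\le2ChR_h(1/\tau_h)\le C_\alpha h\,\tau_h^{1-\alpha}.
\]
So $\tau_h\le C_\alpha h^{1/\alpha}$. Let $\alpha$ increase to $a$. With Part \ref{it:poly-lower} and the last inequality of Theorem \ref{thm:sensitivity}, this proves Part \ref{it:poly-upper}.

For Part \ref{it:decay}, fix $0<\alpha<a<\alpha'<1/2$ and let the constants depend on them. By symmetry, $\Corr_h$ is the autocorrelation function of $\phi_r^{(1)}$. Its Laplace transform is given by the supremum defining $R_h(s)$, with the Dirichlet form of the Glauber dynamics in place of $\Dir$. So it is within constant factors of $R_h(s)$. Then \eqref{eq:tauber} gives $\Corr_h(t)\le Ct^{-\alpha}$ for $t\ge1$. Splitting the Laplace integral at $t$ and using \eqref{eq:Rlower}, we get
\[
c\,s^{\alpha'-1}\le Ct^{1-\alpha}+\Corr_h(t)/s\qquad\text{for }h^{-1/\alpha'}\le s\le1 .
\]
Take $s$ to be a small constant times $t^{-(1-\alpha)/(1-\alpha')}$. If $\alpha,\alpha'$ are close enough to $a$ and $h$ is large, this is allowed for all $1\le t\le h^{1/a-\eps}$. It gives $\Corr_h(t)\ge c\,s^{\alpha'}\ge c\,t^{-a-\eps}$.

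For Part \ref{it:marg-upper}, take $\eps=1/2$ in Lemma \ref{lem:upper-step} and let $s\to0$. This gives $\tR_{h+\ell}(0)\le\tR_h(0)+C\tQ_h(0)+C$ with $\ell$ fixed. By Lemma \ref{lem:qualitative}, $\tQ_h(0)\le\xi\tR_h(0)+C_\xi$ for every $\xi>0$. Hence $\tR_h(0)\le e^{o(h)}$, and we conclude by \eqref{eq:compare} and Theorem \ref{thm:sensitivity}.
\end{proof}

\subsection{Proofs.}
\label{sec:upper-proofs}

\begin{proof}[Proof of Lemma \ref{lem:qualitative}]
Let $\xi_k=\E\big|\E[\phi_r\mid\sigma_{L_k}]\big|^2$, which tends to $0$ by non-reconstruction. For $h>k\ge1$, let $D_k$ be the conditional expectation of $D$ given $\sigma_r$ and the spins at depth at least $k$. It is the ratio of the marginals of $\delta$ and $\mu^{\sigma_r}$ on those levels. The same ratio with $\bar\mu$ in the denominator is $\E[\phi_r\mid\sigma_{L_k}]$. Hence $\E|D_k|^2\le C\xi_k$.

In \eqref{eq:frozen}, apply Lemma \ref{lem:local} to $D-D_k$, and use $2\E[D_k\cdot F]-s\E|F|^2\le\E|D_k|^2/s$. This gives $\tR_h(s)\le C_k+C\xi_k/s$. For $h\le k$ we have $\tR_h(s)\le\tR_h(0)\le C_k$. The first claim follows, and the second follows from \eqref{eq:tauber}.
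\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper-step}]
Write $\tR=\tR_h(s)$, $\tQ=\tQ_h(s)$ and $p=s\tR\le C$. We work on $T_{h+\ell}$, and $D$ refers to this tree. Let $U$ be the set of vertices at depth at most $\ell$, and let $U^c$ be its complement. For $v\in L_\ell$, let $\bar\mu_v,\delta_v,D_v$ be the objects defined above for the subtree $T_v$. For $S\subseteq L_\ell$ put $D_S=\bigotimes_{v\in S}D_v$. We will replace $D$ by a function
\[
\Psi=\sum_{S\subseteq L_\ell}B_S\,D_S,
\]
where each $B_S$ is a linear map from $(\mathbb R^d)^{\otimes S}$ to $\mathbb R^d$ that depends on $\sigma_U$.

\emph{Choice of the coefficients.} We require that for every $S\subseteq L_\ell$ and every spin $x$,
\begin{equation}
\label{eq:match}
\sum_{S'\subseteq S}\E\big[B_{S'}\otimes\phi_{S\setminus S'}\mid\sigma_r=x\big]=\E[\phi_r\otimes\phi_S].
\end{equation}
Let $Z=\theta^\ell\sum_{v\in L_\ell}\phi_v$, and take $B_\emptyset=p(Z-\phi_r)$. Since $\E[Z\mid\sigma_r]=\phi_r$, \eqref{eq:match} holds for $S=\emptyset$. For $S\ne\emptyset$ we let $B_S$ depend on $\sigma_r$ only. Then \eqref{eq:match} defines $B_S$ by induction on $|S|$. Each $B_S$ is affine in $p$, with coefficients bounded by $C_\ell$.

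Let $\Sigma_x$ be the covariance matrix of $Z$ given $\sigma_r=x$. By \eqref{eq:count} and \eqref{eq:moments}, $\sum_x\pi(x)\Sigma_x=A\ell I$. The matrix $\E[(Z-\phi_r)\otimes\phi_v\mid\sigma_r=x]$ is the same for all $v\in L_\ell$, so it equals $\theta^\ell\Sigma_x$. Also $\E[\phi_v\mid\sigma_r]=\theta^\ell\phi_r$. Hence \eqref{eq:match} gives, for $\dist(v,w)=2j$,
\begin{equation}
\label{eq:B}
B_{\{v\}}=\theta^\ell(I-p\Sigma_{\sigma_r}),\qquad
\big|B_{\{v,w\}}-\theta^{\ell+j}\kappa\big|\le Cb^{-\ell}+C_\ell\,p .
\end{equation}

\emph{Replacing $D$ by $\Psi$.} We claim that $\E[D-\Psi\mid\sigma_r,\sigma_{U^c}]=0$. Given $\sigma_U$, the law of $\sigma_{U^c}$ is $\bigotimes_v(\bar\mu_v+\phi_v\cdot\delta_v)$, and multiplication by $D_v$ replaces the factor at $v$ by $\delta_v$. Fix $\sigma_r=x$. The marginal of the signed measure $\Psi\mu^x$ on $U^c$ is therefore
\[
\sum_{S'}\E\Big[B_{S'}\bigotimes_{v\in S'}\delta_v\otimes\bigotimes_{v\notin S'}(\bar\mu_v+\phi_v\cdot\delta_v)\ \Big|\ \sigma_r=x\Big].
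\]
The marginal of $D\mu^x=\delta$ is $\E[\phi_r\bigotimes_v(\bar\mu_v+\phi_v\cdot\delta_v)]$. Expand both products. The coefficients of $\bigotimes_{v\in S}\delta_v\otimes\bigotimes_{v\notin S}\bar\mu_v$ are the two sides of \eqref{eq:match}, which proves the claim.

Now split the expression in \eqref{eq:frozen} as
\[
\big\{2\E[(D-\Psi)\cdot F]-\E\,\G_{U\setminus\{r\}}(F)\big\}+\big\{2\E[\Psi\cdot F]-\E\,\G_{U^c}(F)-s\E|F|^2\big\}.
\]
The first bracket is at most $C_\ell$ by Lemma \ref{lem:local}. We maximize the second separately for each value of $\sigma_U$. Given $\sigma_U$, the measure is a product over the subtrees, and the operator of $\G_{U^c}$ is the sum of the operators $H^{\sigma_v}$ acting on the factors. Each $D_v$ has mean zero in its factor. So the terms of $\Psi$ with different $S$ stay orthogonal under the semigroup, and
\begin{equation}
\label{eq:chaos}
d\tR_{h+\ell}(s)\le C_\ell+\sum_SJ_S,\qquad
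J_S=\E\int_0^\infty e^{-st}\,\tr\Big[B_S\Big(\bigotimes_{v\in S}P^{\sigma_v}(t)\Big)B_S^{\mathsf T}\Big]dt .
\end{equation}
Here the matrices $P^y$ are those of height $h$. We estimate the terms according to the size of $S$.

\emph{The empty set.} We have $J_\emptyset=p^2dA\ell/s=dA\ell p\tR$.

\emph{Singletons.} Put $N^y=\int_0^\infty e^{-st}P^y(t)\,dt$, so that $\sum_y\pi(y)N^y=\tR I$. By \eqref{eq:B}, for any one $v_0\in L_\ell$,
\[
\sum_vJ_{\{v\}}\le d\tR-2p\,\E\,\tr[\Sigma_{\sigma_r}N^{\sigma_{v_0}}]+C_\ell\,p^2\tR .
\]
The trace is nonnegative, and the law of $(\sigma_r,\sigma_{v_0})$ is at least $(1-C|\theta|^\ell)\,\pi\otimes\pi$. So the expectation is at least $(1-C|\theta|^\ell)dA\ell\tR\ge d(A\ell-C)\tR$.

\emph{Pairs.} The sum of $J_S$ over all pairs is the square of a seminorm of the family $(B_{\{v,w\}})$. The law of $(\sigma_v,\sigma_w)$ is at most $(1+Cb^{-j})\,\pi\otimes\pi$. So the constant tensors $\theta^{\ell+j}\kappa$ have squared seminorm at most
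\[
\sum_{j=1}^\ell\tfrac12Ab^{\ell+j}(1+Cb^{-j})\theta^{2(\ell+j)}|\kappa|^2\tQ\le(dA\lambda\ell+C)\tQ .
\]
There are at most $b^{2\ell}$ pairs, so the errors in \eqref{eq:B} have seminorm at most $(C+C_\ell p)\tQ^{1/2}$. By the triangle inequality, the pairs contribute at most $d(A\lambda\ell+C\sqrt\ell+C_\ell p)\tQ$.

\emph{Larger sets.} Since $\trho_h\le C$, these contribute at most $C_\ell\int_0^\infty e^{-st}\trho_h^3\,dt$. By Lemma \ref{lem:qualitative} there is a time $t_\ell$, independent of $h$, after which $C_\ell\trho_h\le1$. So the contribution is at most $\tQ+C_\ell'$.

Substituting the four estimates into \eqref{eq:chaos}, we obtain
\[
\tR_{h+\ell}(s)\le\tR-(A\ell-C-C_\ell p)\,s\tR^2+(A\lambda\ell+C\sqrt\ell+C_\ell p)\,\tQ+C_\ell .
\]
First choose $\ell$ so that $C\sqrt\ell+1\le\eps A\ell$. Then use Lemma \ref{lem:qualitative} to choose $s_0$ so that $C_\ell p\le1$ for all $h$ and all $s\le s_0$.
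\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper-barrier}]
Since $g(\alpha)>\lambda$, we can choose $\eps$ with $\beta:=1-\eps-(\lambda+\eps)/g(\alpha)>0$. Take $\ell,s_0$ from Lemma \ref{lem:upper-step}. By Lemma \ref{lem:qualitative} we may decrease $s_0$ so that $s\tR_h(s)\le1/(2A\ell)$ for all $h$ and all $s\le s_0$.

For a large constant $N$, let $R^*(s)=Ns^{\alpha-1}$. This is $R_\nu$ for the measure with $\rho_\nu(t)=Nt^{-\alpha}/\Gamma(1-\alpha)$, and $Q_\nu(s)=sR^*(s)^2/g(\alpha)$. We show by induction on $h$ that $\tR_h\le R^*$ on $(0,\infty)$.

We have $\tR_h(s)\le\min\{\tR_h(0),C/s\}$. So for large $N$ the claim holds when $h\le\ell$, and it holds for every $h$ when $s>s_0$. Assume it for $h$, and let $s\le s_0$. If $sR^*(s)\ge1/(2A\ell)$, then $\tR_{h+\ell}(s)\le R^*(s)$ by the choice of $s_0$. Otherwise the map $x\mapsto x-(1-\eps)A\ell sx^2$ is increasing on $[0,R^*(s)]$. Moreover $\tQ_h\le Q_\nu$, by the remark after \eqref{eq:swap}. Lemma \ref{lem:upper-step} then gives
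\[
\tR_{h+\ell}(s)\le R^*(s)-A\ell\beta N^2s^{2\alpha-1}+C_\eps .
\]
Since $s^{2\alpha-1}\ge1$, the right side is at most $R^*(s)$ once $N^2\ge C_\eps/(A\ell\beta)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKMP} N.~Berger, C.~Kenyon, E.~Mossel and Y.~Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131, 2005.

\bibitem{BCMR} C.~Borgs, J.~Chayes, E.~Mossel and S.~Roch. The Kesten--Stigum reconstruction bound is tight for roughly symmetric binary channels. \emph{FOCS}, 2006. arXiv:math/0604366.

\bibitem{CFLPRR} F.~Caltagirone, U.~Ferrari, L.~Leuzzi, G.~Parisi, F.~Ricci-Tersenghi and T.~Rizzo. On the critical slowing down exponents of mode coupling theory. arXiv:1111.6420.

\bibitem{CPR} F.~Caltagirone, G.~Parisi and T.~Rizzo. Dynamical critical exponents for the mean-field Potts glass. arXiv:1202.5751.

\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli. Mixing time of a kinetically constrained spin model on trees: power law scaling at criticality. \emph{Probab. Theory Related Fields} 161, 2015.

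\bibitem{DS} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6, 1996.

\bibitem{DLP} J.~Ding, E.~Lubetzky and Y.~Peres. Mixing time of critical Ising model on trees is polynomial in the height. \emph{Comm. Math. Phys.} 295, 2010.

\bibitem{Gotze} W.~G\"otze. \emph{Complex Dynamics of Glass-Forming Liquids: A Mode-Coupling Theory}. Oxford University Press, 2009.

\bibitem{KS} H.~Kesten and B.~P.~Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} 37, 1966.

\bibitem{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T.~Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244, 2004.

\bibitem{MSW} F.~Martinelli, A.~Sinclair and D.~Weitz. Glauber dynamics on trees: boundary conditions and mixing time. \emph{Comm. Math. Phys.} 250, 2004.

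\bibitem{O3} OpenAI. The exact reconstruction threshold for the three-state symmetric channel. Preprint, github.com/openai/math, September 2026.

\bibitem{O4} OpenAI. The reconstruction threshold for the ferromagnetic four-state Potts model. Preprint, github.com/openai/math, October 2026.

\bibitem{PR} G.~Perrupato and T.~Rizzo. Theory of kinetically-constrained-models dynamics. \emph{SciPost Phys.} 18, 020, 2025.

\bibitem{RSVVY} R.~Restrepo, D.~\v{S}tefankovi\v{c}, J.~C.~Vera, E.~Vigoda and L.~Yang. Phase transition for Glauber dynamics for independent sets on regular trees. arXiv:1007.2255.

\bibitem{Sly} A.~Sly. Reconstruction for the Potts model. \emph{Ann. Probab.} 39, 2011. arXiv:0811.1208.

\bibitem{SZ} A.~Sly and Y.~Zhang. Glauber dynamics of colorings on trees. arXiv:1412.3156.

\bibitem{TVVY} P.~Tetali, J.~C.~Vera, E.~Vigoda and L.~Yang. Phase transition for the mixing time of the Glauber dynamics for coloring regular trees. arXiv:0908.2665.

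\end{thebibliography}

\end{document}
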